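\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{cor}[thm]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{\sc Example}
\newtheorem{de}[thm]{\sc Definition}
\newtheorem{rem}[thm]{\sc Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Xb}{\overline X}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[CR Yamabe constants in affine varieties]{Embedded CR manifolds in affine varieties and their Yamabe constants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32V05, 32V15; Secondary 32W20, 32Q20, 14R05}

\begin{abstract}
Let $X$ be a smooth affine surface with normal crossing boundary $D$. We determine the best CR Yamabe constant that the boundaries of a strictly pseudoconvex exhaustion of $X$ can reach, whenever it is negative. It is $-2\pi\inf (K+D)\cdot A/\sqrt{A^2}$, the infimum being taken over effective ample divisors $A$ with support $D$. It is negative exactly when this infimum is positive. For affine manifolds of log general type in any dimension $n$ we prove the upper bound $-2\pi(n-1)\vol(K+D)^{1/n}$ and show that it is sharp. No symmetry or algebraicity is assumed of the domains. These results are CR counterparts of LeBrun's formula for the Yamabe invariant of a surface of general type.
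\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected Stein manifold of dimension $n\geq2$. We write $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$. A \emph{domain} will always be a connected, relatively compact open set $\Omega\subset X$ with smooth strictly pseudoconvex boundary $M$. An \emph{exhaustion} is a sequence of domains that eventually contain any given compact set.

Each defining function $u$ of $\Omega$ gives a contact form $\theta=d^cu|_M$. Its Webster curvature is denoted by $R$, and is normalized so that $R=n(n-1)$ for $u=|z|^2-1$ in $\C^n$. The CR Yamabe constant of $M$ is
\[
Y(M)=\inf_\theta\frac{\int_MR\,\theta\wedge d\theta^{n-1}}{\big(\int_M\theta\wedge d\theta^{n-1}\big)^{(n-1)/n}} .
\]
Put $R_-=\max(-R,0)$. The transformation law for $R$ (see \cite{JL}) and H\"older's inequality give, for every $\theta$,
\begin{equation}\label{holder}
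Y(M)\geq-\Big(\int_MR_-^n\,\theta\wedge d\theta^{n-1}\Big)^{1/n}.
\end{equation}

Chanillo, Chiu and Yang \cite{CCY1} proved that a closed CR three-manifold is embeddable if its Paneitz operator is non-negative and its Yamabe constant is positive. In \cite{CCY2} they asked how much of the converse holds. For the Paneitz operator the question was settled by Takeuchi \cite{Ta}: it is non-negative on every embeddable structure. For the Yamabe constant, \cite{CCY2} proves positivity on ellipsoids and expects it to fail in general. It does fail, as the following standard example shows.

\begin{exa}\label{tube}
Let $X$ be the complement of a smooth ample curve $D$ of genus $g\geq2$ in a projective surface. Removing thin round tubes about $D$ gives an exhaustion of $X$. For a suitable metric the boundaries converge to a circle bundle over $D$ of constant Webster curvature. Its Yamabe constant is $-2\pi(2g-2)/\sqrt{D^2}$.
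\end{exa}

Round tubes are very special among the hypersurfaces of $X$. One would like to know whether the negative curvature is forced by $X$ itself, or whether domains of some other shape do better. This leads to the following biholomorphic invariant.

\begin{de}
The \emph{CR Yamabe invariant} of $X$ is
\[
\sigma(X)=\sup\ \limsup_{k\to\infty}Y(\partial\Omega_k),
\]
where the supremum runs over all exhaustions $\{\Omega_k\}$ of $X$.
\end{de}

This is a supremum of infima, like the Yamabe invariant of a smooth manifold. For a compact complex surface of general type, LeBrun showed by Seiberg--Witten theory that the latter equals $-4\pi\sqrt{2c_1^2}$, with $c_1^2$ computed on the minimal model; see \cite{Le}. Our main result is a formula of this kind for $\sigma$.

When $X$ is affine, we write $X=\Xb\setminus D$ with $\Xb$ smooth and projective and $D=\sum D_j$ a simple normal crossing divisor. The canonical divisor of $\Xb$ is denoted by $K$. If $n=2$, then $D$ is the support of an effective ample divisor \cite{Go}, and we set
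\[
\lambda(X)=\inf\Big\{\frac{(K+D)\cdot A}{\sqrt{A^2}}\ :\ A=\sum m_jD_j\text{ ample},\ m_j>0\Big\}.
\]
This number, possibly $-\infty$, depends only on the genera and the intersection matrix of the curves $D_j$.

\begin{thm}\label{main}
Let $X$ be any smooth affine surface.

(a) If $\lambda(X)>0$, then $\sigma(X)=-2\pi\lambda(X)$.

(b) If $\lambda(X)\leq0$, then $\sigma(X)\geq0$.
\end{thm}

Together with \eqref{holder}, this bounds the curvature of every large hypersurface.

\begin{cor}
Let $0<c<2\pi\lambda(X)$. There is a compact set $E\subset X$ such that, for every domain $\Omega\supset E$ and every contact form on $\partial\Omega$,
\[
\int_{\partial\Omega}R_-^2\,\theta\wedge d\theta\geq c^2 .
\]
In particular no contact form on $\partial\Omega$ has non-negative Webster curvature.
\end{cor}

The method works in all dimensions and does not need $X$ to be algebraic. We call $X$ \emph{Liouville} if every plurisubharmonic function on $X$ that is bounded above is constant. Affine manifolds are Liouville. For a volume form $\nu$, we write $\log\nu$ for the logarithm of its density in holomorphic coordinates.

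\begin{thm}\label{stein}
Let $X$ be a Liouville Stein manifold. Let $\nu\geq0$ be a continuous volume form with $0<\int_X\nu<\infty$. Assume that $\log\nu$ is plurisubharmonic and that $\nu^p$ is smooth for some integer $p\geq1$. Then
\[
\sigma(X)\leq-(n-1)\Big(\int_{\{\nu>0\}}(dd^c\log\nu)^n\Big)^{1/n}.
\]
\end{thm}

A complete manifold of finite volume is parabolic. So if a Stein manifold carries a complete K\"ahler metric of finite volume with $\Ric\omega=-\omega$, then $\sigma(X)\leq-(n-1)(\int_X\omega^n)^{1/n}$.

Recall that an affine manifold is of \emph{log general type} if the volume $\vol(K+D)=\limsup_p n!\,h^0(p(K+D))/p^n$ is positive.

\begin{thm}\label{main2}
Let $X$ be an affine manifold of log general type. Then
\[
\sigma(X)\leq-2\pi(n-1)\vol(K+D)^{1/n}.
\]
Equality holds if $D$ is the support of an effective ample divisor, and $K+D$ is nef and numerically equivalent to an effective $\mathbb Q$-divisor supported in $D$.
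\end{thm}

\begin{exa}
In Example \ref{tube} the round tubes are optimal. This includes the complement of an ample section of a ruled surface of genus $g\geq2$, which is not of log general type. For a product of two affine curves with Euler characteristics $\chi_1,\chi_2<0$ we get $\sigma=-2\pi\sqrt{2\chi_1\chi_2}$. Finally, remove from $\C^n$ a hypersurface of degree $d>n$ which, together with the hyperplane at infinity, has simple normal crossings. Then $\sigma=-2\pi(n-1)(d-n)$. Here all the CR manifolds in question are hypersurfaces of $\C^n$.
\end{exa}

\begin{rem}
Dietrich \cite{Di} defined a Yamabe invariant of contact manifolds and bounded it from below. Sung and Takeuchi \cite{ST} studied the dependence of $Y$ on the CR structure. The closest earlier work we know is that of Lahdili, Legendre and Scarpa \cite{LLS}, who relate the CR Yamabe energy of Sasakian manifolds to test configurations. The hypersurfaces considered here have no Reeb symmetry, and neither their topology nor their shape is controlled.
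\end{rem}

For the upper bounds, in Sections \ref{MA} and \ref{large}, we test $Y(\partial\Omega)$ on the contact form of an approximate extremal function of a fixed compact set. Its total Webster curvature is controlled by a monotone flux. This monotonicity is a form of the curvature property of Monge--Amp\`ere foliations found by Bedford and Burns \cite{BB}, and of the convexity of the Mabuchi energy \cite{BeB,CLP}. Related Bochner arguments appear in \cite{LW}. Averaging the flux over all levels leaves an error that tends to zero whatever the shape of $\Omega$. The main term is then estimated by solving a second Monge--Amp\`ere equation, an idea taken from Demailly's proof of the Khovanskii--Teissier inequalities \cite{De}. Section \ref{level} constructs exhaustions that give lower bounds, and Section \ref{surf} proves Theorem \ref{main}.

\section{The total Webster curvature of a Monge--Amp\`ere potential}\label{MA}

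For a K\"ahler form $\omega$ we put $\Ric\omega=-dd^c\log\omega^n$, $\Scal\omega=\tr_\omega\Ric\omega$ and $\Delta=\tr_\omega dd^c$. Given a smooth strictly plurisubharmonic function $u$, we write
\[
\omega=dd^cu,\qquad w=|\partial u|^2_\omega,\qquad\mu=d^cu\wedge\omega^{n-1}.
\]
Then
\begin{equation}\label{mu}
d\mu=\omega^n,\qquad n\,du\wedge\mu=w\,\omega^n .
\end{equation}
If $dv=a\,du$ along a regular level set of $u$, then on that level set
\begin{equation}\label{scale}
d^cv\wedge(dd^cv)^{n-1}=a^n\mu .
\end{equation}
Up to sign, Fefferman's determinant of $u$ is $(w-u)\det(u_{i\bar j})$. Put
\[
\Xi=dd^c\log\big((w-u)\,\omega^n\big).
\]
On a regular level set $\{u=0\}$, with $\theta=d^cu$, the formula of Li and Luk \cite[Theorem 1.1]{LL} reads
\begin{equation}\label{webster}
R=-\tr_b\Xi+\frac{n(n-1)}w=\tr_b\big(\Ric\omega-dd^c\log w\big)+\frac{n^2-1}w .
\end{equation}
Here $\tr_b$ is the trace over the complex tangent space with respect to the Levi form. The second expression follows from the first because $dd^c\log(w-u)=dd^c\log w-\omega/w$ on that space.

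We use the following theorem of Guan and Li \cite[Theorem 1.1]{GL}. Let $\overline W$ be a compact complex manifold with smooth boundary and $\nu$ a smooth positive volume form on it. Suppose $\underline v$ is smooth and strictly plurisubharmonic on $\overline W$, with $(dd^c\underline v)^n\geq\nu$. Then $(dd^cv)^n=\nu$ has a smooth strictly plurisubharmonic solution on $\overline W$ with $v=\underline v$ on $\partial W$. By the maximum principle, $v\geq\underline v$.

Fix a smooth strictly plurisubharmonic exhaustion function $\rho$ of $X$ such that $0$ is a regular value and $\Omega_0=\{\rho<0\}$ is non-empty. Fix also a smooth positive volume form $\nu_*$ on $X$ with $dd^c\log\nu_*\geq0$. Let $\Omega\supset\overline\Omega_0$ be a domain, with strictly plurisubharmonic defining function $\rho_\Omega$, and put $W=\Omega\setminus\overline\Omega_0$.

For small $a>0$ and large $b$, let $\underline h$ be a regularized maximum of $-1+a\rho$ and $b\rho_\Omega$. It equals the first function near $\partial\Omega_0$ and the second near $\partial\Omega$. So for all small $\ep'>0$ we can solve
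\[
(dd^ch)^n=\ep'\nu_*\ \text{ on }\overline W,\qquad h|_{\partial\Omega_0}=-1,\qquad h|_{\partial\Omega}=0 .
\]
The solution lies between $\underline h$ and the harmonic function, for the metric $dd^c\rho$, with the same boundary values. Hence $|dh|$ on $\partial W$ stays between positive constants as $\ep'\to0$. Put $u=Th$, with $T>0$ chosen so that
\begin{equation}\label{pot}
\int_{\partial\Omega_0}\mu=1.\qquad\text{Then}\quad\omega^n=\ep\nu_*,\quad\ep=T^n\ep'.
\end{equation}
By \eqref{scale}, $T$ also stays between positive constants, so $\ep$ can be made arbitrarily small. We extend $u$ by the constant $-T$ to $\Omega_0$. Since $u>-T$ on $W$, the extension is continuous and plurisubharmonic. We call $u$ a \emph{potential} of $\Omega$, with \emph{height} $T$ and \emph{parameter} $\ep$.

\begin{prop}\label{bochner}
For a potential, $\Xi\wedge\omega^{n-1}\geq0$ on $\overline W$.
\end{prop}

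\begin{proof}
Note that $w-u>0$ on $\overline W$. We take covariant derivatives in a unitary frame for $\omega$, so that $u_{i\bar j}=\delta_{ij}$. Let $\xi$ be the $(1,0)$-gradient of $u$, so that $|\xi|^2=w\leq w-u$. Then
\[
(w-u)_k=\sum_iu_{ik}u_{\bar i},\qquad\Delta(w-u)=\sum_{i,k}|u_{ik}|^2+\Ric(\xi,\bar\xi).
\]
By the Cauchy--Schwarz inequality, $|\partial(w-u)|^2\leq(w-u)\sum|u_{ik}|^2$. Since $\Ric\omega=-dd^c\log\nu_*\leq0$, we get
\[
\Delta\log(w-u)\geq\frac{\Ric(\xi,\bar\xi)}{w-u}\geq\Scal\omega .
\]
This says that $\tr_\omega\Xi\geq0$.
\end{proof}

For a smooth closed real $(1,1)$-form $\eta$ on $\overline\Omega$ and $-T<t\leq0$, put
\[
I(\eta,t)=\int_{\{u<t\}}\eta\wedge(dd^cu)^{n-1},
\]
in the sense of Bedford and Taylor \cite{BT}. For regular values $t$ this equals $\int_{\{u=t\}}d^cu\wedge\eta\wedge\omega^{n-2}$. If $\eta\geq0$, it is non-negative and non-decreasing in $t$. We average it against the weight $g(t)=1-e^t$:
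\[
\overline I(\eta)=\frac1G\int_{-T}^0g(t)I(\eta,t)\,dt,\qquad G=\int_{-T}^0g(t)\,dt=T-1+e^{-T}.
\]

\begin{prop}\label{key}
Let $\nu$ be any smooth positive volume form on $\overline\Omega$, and put
\[
\mathcal E=\int_{\partial\Omega_0}\log\Big(\frac{n\,du\wedge\mu}{\nu}\Big)\mu .
\]
Then, as $\ep\to0$ with $\Omega$ and $\nu$ fixed,
\[
\frac{Y(\partial\Omega)}{n-1}\leq-\overline I(dd^c\log\nu)+\frac{\nu(\Omega)+\max(\mathcal E,0)}G+O(\ep).
\]
\end{prop}

\begin{proof}
For regular values $t$ let
\[
\Phi(t)=\int_{\{u=t\}}d^cu\wedge\Xi\wedge\omega^{n-2}.
\]
Stokes' theorem and Proposition \ref{bochner} give $\Phi(t)\leq\Phi(0)$. By \eqref{mu}, \eqref{pot} and the lower bound for $|du|$ on $\partial\Omega$,
\[
\int_{\partial\Omega}\mu=1+O(\ep),\qquad\int_{\partial\Omega}\frac\mu w=O(\ep).
\]
Testing the Yamabe quotient on $\theta=d^cu$ and using \eqref{webster}, we obtain
\begin{equation}\label{flux}
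\frac{Y(\partial\Omega)}{n-1}\leq-\Phi(0)+O(\ep)\leq-\frac1G\int_{-T}^0g\Phi\,dt+O(\ep).
\end{equation}

Write $\Xi=\eta+dd^cf$, where $\eta=dd^c\log\nu$ and $e^f=(w-u)\omega^n/\nu$. Then
\[
\Phi(t)=I(\eta,t)+\int_{\{u=t\}}d^cf\wedge\omega^{n-1}.
\]
We have $du\wedge d^cf\wedge\omega^{n-1}=df\wedge\mu$ and $g(0)=0$. The coarea formula and Stokes' theorem therefore give
\begin{align*}
\int_{-T}^0g\Phi\,dt-G\,\overline I(\eta)&=\int_Wg(u)\,df\wedge\mu\\
&=-g(-T)\int_{\partial\Omega_0}f\mu+\int_We^uf\,du\wedge\mu-\int_Wg(u)f\,\omega^n .
\end{align*}
We estimate the three terms in turn.

On $\partial\Omega_0$ we have $e^f=(n\,du\wedge\mu+T\ep\nu_*)/\nu$, and $du\wedge\mu$ is bounded below there by \eqref{scale}. So $\int_{\partial\Omega_0}f\mu=\mathcal E+O(\ep)$.

Next put $x=du\wedge\mu/\nu\geq0$. Then $e^f\geq x$, so $f\,du\wedge\mu\geq(x\log x)\,\nu\geq-\nu$. The second term is thus at least $-\nu(\Omega)$.

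Finally $g(u)f\leq e^f\leq C\ep(w+T)$, while
\[
\int_W(w+T)\,\omega^n=n\int_Wdu\wedge\mu+O(\ep)=nT+O(\ep).
\]
So the third term is at least $-C\ep$. Substituting in \eqref{flux} completes the proof.
\end{proof}

\section{Large domains in a Liouville manifold}\label{large}

In this section $X$ is Liouville and $\{\Omega_k\}_{k\geq1}$ is an exhaustion, with $\Omega_k\supset\overline\Omega_0$. The Liouville property enters through the following fact.

\begin{prop}\label{liouville}
Let $U_k\supset\overline\Omega_0$ be open sets that eventually contain any given compact set. Let $\varphi_k\leq0$ be plurisubharmonic on $U_k$, with $\max_{\overline\Omega_0}\varphi_k=-1$. Then $\varphi_k\to-1$ in $L^1_{\rm loc}$, and $\limsup_k\max_E\varphi_k\leq-1$ for every compact set $E$.
\end{prop}

\begin{proof}
The normalization makes the sequence relatively compact in $L^1_{\rm loc}$. Each limit is plurisubharmonic and bounded above on $X$, so it is a constant $c$. Clearly $c\leq-1$. Hartogs' lemma gives $\limsup\max_E\varphi_k\leq c$ along the subsequence, and taking $E=\overline\Omega_0$ shows that $c=-1$.
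\end{proof}

\begin{prop}\label{asym}
Let $\nu_k$ be smooth positive volume forms on $\overline\Omega_k$. Assume that $\nu_k(\Omega_k)$ is bounded, and that $(\nu_*/\nu_k)^\kappa$ is bounded in $L^1(\partial\Omega_0)$ for some $\kappa>0$. Then there are potentials $u_k$ of $\Omega_k$, with heights $T_k$ and parameters $\ep_k$, such that
\begin{equation}\label{good}
\ep_k\nu_*(\Omega_k)\to0,\qquad T_k\to\infty,\qquad u_k/T_k\to-1\ \text{ locally uniformly},
\end{equation}
and
\[
Y(\partial\Omega_k)\leq-(n-1)\,\overline I_k(dd^c\log\nu_k)+o(1).
\]
\end{prop}

\begin{proof}
Choose $\ep_k$ so small that $\ep_k\nu_*(\Omega_k)$ and the term $O(\ep)$ in Proposition \ref{key} are at most $1/k$. Since $u_k/T_k\geq-1$, Proposition \ref{liouville} gives the last assertion in \eqref{good}.

Write $du_k=a_k\,d\rho$ on $\partial\Omega_0$. On a fixed collar outside $\Omega_0$ we have $0\leq u_k+T_k\leq o(T_k)$. A harmonic barrier on this collar gives $\max a_k=o(T_k)$. Put $\mu_\rho=d^c\rho\wedge(dd^c\rho)^{n-1}$. On $\partial\Omega_0$ the form $\mu_k=a_k^n\mu_\rho$ has mass one, and so $T_k\to\infty$.

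Let $q_k=n\,d\rho\wedge\mu_\rho/\nu_k$. For large $k$ we have $a_k\leq T_k$, and Jensen's inequality gives
\[
\mathcal E_k=\int_{\partial\Omega_0}\log(a_k^{n+1}q_k)\,\mu_k\leq(n+1)\log T_k+\frac1\kappa\log\Big(T_k^n\int_{\partial\Omega_0}q_k^\kappa\mu_\rho\Big).
\]
Thus $\mathcal E_k\leq C\log T_k$, whereas $G_k\geq T_k-1$. Now apply Proposition \ref{key}.
\end{proof}

The next estimate takes the place of the Hodge index theorem.

\begin{prop}\label{hodge}
Let the potentials $u_k$ satisfy \eqref{good}. Let $\varpi\geq0$ be a smooth volume form with compact support in $\Omega_0$ and mass $m>0$. Let $\eta_k\geq0$ be smooth closed $(1,1)$-forms on $\overline\Omega_k$ with $\eta_k^n\geq\varpi$. Let $0<\delta<1$, and let $t_k\in[-(1-\delta)T_k,0]$ be regular values of $u_k$. Then
\[
\liminf_{k\to\infty}I_k(\eta_k,t_k)\geq m^{1/n}.
\]
\end{prop}

\begin{proof}
The set $U_k=\{u_k<t_k\}$ is a finite union of domains. By \eqref{good}, these sets eventually contain any given compact set. The function $u_k-t_k$ vanishes on $\partial U_k$ and equals $-\tau_k$ on $\overline\Omega_0$, where $\tau_k=T_k+t_k$. By the theorem of Guan and Li we can solve
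\[
(dd^cv_k)^n=\frac\varpi m+2^n\ep_k\nu_*\ \text{ on }\overline U_k,\qquad v_k|_{\partial U_k}=0 .
\]
Put $b_k=-\max_{\overline\Omega_0}v_k>0$, and fix $\gamma\in(1,2)$.

We claim that $b_k\leq\gamma\tau_k$ for large $k$. If not, then $v_k\leq\gamma(u_k-t_k)$ on the boundary of $U_k\setminus\overline\Omega_0$. In this region $(dd^cv_k)^n\geq\gamma^n(dd^cu_k)^n$, so the inequality holds throughout it. Hence $dv_k=a\,du_k$ on $\partial U_k$ with $a\geq\gamma$. By \eqref{scale},
\[
1+2^n\ep_k\nu_*(U_k)=\int_{U_k}(dd^cv_k)^n\geq\gamma^n\int_{\partial U_k}\mu_k\geq\gamma^n .
\]
For large $k$ this contradicts \eqref{good}, and the claim follows.

Let $E_k=\Omega_0\cap\{v_k>-\gamma b_k\}$. Proposition \ref{liouville}, applied to $v_k/b_k$, shows that $\varpi(E_k)\to m$. By the claim, $u_k-t_k<\gamma^{-2}v_k$ on $E_k$. Both functions vanish on $\partial U_k$. The comparison principle \cite{BT} and the arithmetic-geometric mean inequality now give
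\[
I_k(\eta_k,t_k)\geq\gamma^{-2(n-1)}\int_{E_k}\eta_k\wedge(dd^cv_k)^{n-1}\geq\gamma^{-2(n-1)}m^{-(n-1)/n}\,\varpi(E_k).
\]
Let $k\to\infty$ and then $\gamma\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stein}]
Put $\eta=dd^c\log\nu$ on $\{\nu>0\}$. Let $\chi$ be smooth, with $0\leq\chi<1$ and compact support in $\{\nu>0,\ \eta^n>0\}$. Put $\varpi=\chi\eta^n$ and $m=\int\varpi$. Because $\log\nu$ is plurisubharmonic, a small positive power of $\nu_*/\nu$ is integrable on any given compact set. By the coarea formula we may subtract a constant from $\rho$ so that $0$ is still a regular value, $\supp\chi\subset\Omega_0$, and $(\nu_*/\nu)^\kappa\in L^1(\partial\Omega_0)$ for some $\kappa>0$.

Given an exhaustion, put $\nu_k=(\nu^p+c_k\nu_*^p)^{1/p}$ with $c_k>0$. This form is smooth and positive, $\nu_k\geq\nu$, and $\eta_k=dd^c\log\nu_k\geq0$. For small $c_k$ we also have $\nu_k(\Omega_k)\leq\nu(X)+1$ and $\eta_k^n\geq\varpi$. So Proposition \ref{asym} applies.

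Fix $\delta$ and choose regular values $t_k$ with $0\leq t_k+(1-\delta)T_k\leq1$. Since $I_k(\eta_k,\cdot)$ is non-negative and non-decreasing,
\[
\overline I_k(\eta_k)\geq(1-\delta-o(1))\,I_k(\eta_k,t_k).
\]
Proposition \ref{hodge}, which is not needed if $m=0$, gives
\[
\limsup Y(\partial\Omega_k)\leq-(n-1)(1-\delta)m^{1/n}.
\]
Finally let $\delta\to0$ and $m\to\int\eta^n$.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{main2}]
Let $L=K+(1-\delta)D$, with $\delta>0$ small and rational. For sufficiently divisible $p$, regard a basis $\{f_i\}$ of $H^0(\Xb,pL)$ as holomorphic $p$-canonical forms on $X$. Put $\nu=(\sum|f_i|^2)^{1/p}$. Where $D=\{z_1\cdots z_l=0\}$, the density of $\nu$ is $O(|z_1\cdots z_l|^{2\delta-2})$. So $\nu$ has finite mass, and Theorem \ref{stein} applies.

The integral in that theorem is $(2\pi/p)^n$ times the moving self-intersection number of $|pL|$. By Fujita's theorem \cite[Theorem 11.4.11]{La}, its upper limit as $p\to\infty$ is $(2\pi)^n\vol(L)$. Let $\delta\to0$ and use the continuity of the volume.
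\end{proof}

\section{The Webster curvature of K\"ahler--Einstein level sets}\label{level}

We now construct exhaustions of an affine manifold $X=\Xb\setminus D$. For use in Section \ref{surf}, when $n=2$ we allow $\Xb$ to have finitely many singular points on $D$. At such a point the pair is required to be the quotient of $(\C^2,\{z_1=0\})$ by a cyclic group acting freely off the origin. Smoothness and integration are then understood in the orbifold sense. The quotient maps are unramified over $X$, so they do not affect the local arguments below.

Let $D_j^\circ$ be $D_j$ with the other components removed. A metric on $X$ is of \emph{Poincar\'e type} if, wherever $D=\{z_1\cdots z_l=0\}$, it is comparable to the product of $l$ hyperbolic cusps and a Euclidean factor. The same term is used on $D_j^\circ$.

\begin{prop}\label{lower}
Let $A=\sum m_jD_j$ be an ample $\mathbb Q$-divisor with all $m_j>0$. Let $\alpha$ be a smooth closed real $(1,1)$-form in $2\pi c_1(A-K-D)$. Then each $D_j^\circ$ carries a K\"ahler metric $\omega_j$ of Poincar\'e type with
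\[
\Ric\omega_j=-\omega_j+\alpha|_{D_j},\qquad\int_{D_j^\circ}\omega_j^{n-1}=(2\pi)^{n-1}A^{n-1}\cdot D_j ,
\]
and
\begin{equation}\label{lowerb}
\sigma(X)\geq-\Big(2\pi\sum_jm_j\int_{D_j^\circ}(\Scal\omega_j)_-^n\,\omega_j^{n-1}\Big)^{1/n}.
\end{equation}
\end{prop}

\begin{proof}
\emph{The potential.} Let $e^{-x_j}$ be the squared norm of the defining section of $D_j$. Choose the norms so that $\omega_A=\sum m_j\,dd^cx_j$ extends to a K\"ahler form on $\Xb$, and scale them so that all $x_j$ are large. Put
\[
\psi_0=\sum m_jx_j-2\sum\log x_j,\qquad\omega_0=dd^c\psi_0 .
\]
This is the Carlson--Griffiths metric, which is complete and of Poincar\'e type. By the $dd^c$-lemma there is a smooth volume form $\Upsilon$ on $\Xb$ with $dd^c\log(\Upsilon\prod e^{x_j})=\omega_A-\alpha$ on $X$. Define $F$ by
\[
e^F\omega_0^n=\Upsilon\prod e^{x_j}x_j^{-2}.
\]

Where $D=\{z_1\cdots z_l=0\}$ we use the quasi-coordinates $z_i=e^{-s_i\zeta_i}$, $i\leq l$. Here the $s_i$ are large parameters and the $\zeta_i$ lie in a fixed small disc about $1$. In these charts $\omega_0$ is uniformly equivalent to the Euclidean metric, and $\omega_0$ and $F$ are bounded with all their derivatives \cite{Ko,TY}. Under these conditions the theorem of Cheng and Yau \cite[Theorem 4.4]{CY} provides a function $\varphi$, bounded with all its derivatives, such that $\omega=\omega_0+dd^c\varphi$ is comparable to $\omega_0$ and
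\begin{equation}\label{KE}
\omega^n=e^{\varphi+F}\omega_0^n .
\end{equation}
Thus $\Ric\omega=-\omega+\alpha$, and $\omega=dd^c\psi$ for the exhaustion function $\psi=\psi_0+\varphi$. The form $\omega-\omega_A$ has a bounded primitive, so Stokes' theorem on a complete manifold of finite volume gives $\int_X\omega^n=(2\pi)^nA^n$.

\emph{A uniform bound for $R$.} In a quasi-coordinate chart, $x_i-2s_i\re\zeta_i$ is bounded with all its derivatives. Suppose $s=\max s_i$ is large. Then the derivatives of $\psi/s$ of each positive order are bounded, and $|d\psi|\geq cs$. So with $w=|\partial\psi|_\omega^2$, the function $w/s^2$ is bounded below and has bounded derivatives.

It follows that $\psi$ has no critical points near infinity, and that $\{\psi<t\}$ is a domain for large $t$. By \eqref{webster}, applied to $\psi-t$, the Webster curvature of $d^c\psi$ on $M_t=\{\psi=t\}$ is bounded independently of $t$.

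\emph{The limit along $D_j^\circ$.} For K\"ahler--Einstein metrics the splitting below is known \cite{Sch,RZ}; we give an argument that covers our case. Take coordinates $(z_1,z')$ at a point of $D_j^\circ$, with $D_j=\{z_1=0\}$. Put $z_1=e^{-s\zeta}$, where $\zeta$ ranges over the half-plane $\Pi=\{\re\zeta>0\}$. As $s\to\infty$, the form $\omega_0$ converges locally smoothly to $\omega_\Pi+\omega_{0,j}$, where
\[
\omega_\Pi=-2dd^c\log\re\zeta,\qquad\omega_{0,j}=\Big(\omega_A-2\sum_{i\neq j}dd^c\log x_i\Big)\Big|_{D_j^\circ}.
\]
Likewise $F$ converges to a function of $z'$ alone.

A change of coordinates changes $\zeta$ by $O(1/s)$. Hence the subsequential limits of $\varphi$ are defined on all of $\Pi\times D_j^\circ$, and are bounded solutions of the limit of \eqref{KE}. By the Omori--Yau maximum principle there is only one bounded solution whose metric is comparable to $\omega_\Pi+\omega_{0,j}$. It is therefore invariant under the automorphisms of $\Pi$, so it is a function $\varphi_j$ on $D_j^\circ$. Consequently
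\[
\omega\to\omega_\Pi+\omega_j,\qquad\omega_j=\omega_{0,j}+dd^c\varphi_j .
\]
The equation for $\Ric\omega_j$ follows by passing to the limit. The volume of $\omega_j$ is computed in the same way as that of $\omega$.

\emph{The curvature integral.} Take $s=t/(2m_j)$. Then $\psi/s\to2m_j\re\zeta$ smoothly. So $M_t$ converges to $\{\re\zeta=1\}$, and its complex tangent spaces converge to those of $D_j^\circ$. Also $w/s^2$ converges to a positive function of $\zeta$ alone. By \eqref{webster}, $R\to\Scal\omega_j$ uniformly over compact subsets of $D_j^\circ$.

Moreover $d^c\psi/s\to m_j\,d\operatorname{Im}\zeta$, and $\operatorname{Im}\zeta$ has period $2\pi/s$. So over compact subsets of $D_j^\circ$, the measure $\mu=d^c\psi\wedge\omega^{n-1}$ on $M_t$ converges to $2\pi m_j\omega_j^{n-1}$. These limit measures have total mass
\[
(2\pi)^n\sum m_jA^{n-1}\cdot D_j=(2\pi)^nA^n,
\]
while $\int_{M_t}\mu\leq\int_X\omega^n=(2\pi)^nA^n$. Thus the part of $M_t$ near the crossings of $D$ carries arbitrarily little mass. As $R$ is bounded,
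\[
\lim_{t\to\infty}\int_{M_t}R_-^n\,\mu=2\pi\sum_jm_j\int_{D_j^\circ}(\Scal\omega_j)_-^n\,\omega_j^{n-1}.
\]
Now \eqref{lowerb} follows from \eqref{holder}.
\end{proof}

\begin{proof}[Proof of the equality in Theorem \ref{main2}]
Let $B\equiv K+D$ be effective and supported in $D$, and let $H$ be effective and ample with support $D$. For rational $\delta>0$ take $A=B+\delta H$, and let $\alpha$ be a K\"ahler form in $2\pi\delta c_1(H)$. Then $\Scal\omega_j\geq-(n-1)$, and \eqref{lowerb} gives $\sigma(X)\geq-2\pi(n-1)(A^n)^{1/n}$. As $\delta\to0$, the number $A^n$ tends to $(K+D)^n=\vol(K+D)$.
\end{proof}

\section{The Yamabe invariant of an affine surface}\label{surf}

From now on $n=2$. Fix an effective ample divisor $H$ with support $D$, and note that $D$ is connected. Consider the polyhedral cone of real divisors
\[
\mathcal C=\Big\{A=\sum m_jD_j\ :\ m_j\geq0\text{ and }A\cdot D_j\geq0\text{ for all }j\Big\}.
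\]
Its elements are nef. For a real divisor $B$ put
\[
\lambda(B)=\inf\{B\cdot A\ :\ A\in\mathcal C,\ A^2=1\}.
\]
If $A\in\mathcal C$ and $\delta>0$, then $A+\delta H$ is ample with support $D$. Hence $\lambda(K+D)=\lambda(X)$. Both bounds in Theorem \ref{main} come from the following analogue of the Zariski decomposition.

\begin{prop}\label{zariski}
We have $\lambda(B)>0$ if and only if $B$ is positive on $\mathcal C\setminus\{0\}$. In that case there are $P\in\mathcal C$ and an effective real divisor $Z$ supported in $D$ such that
\[
P^2=\lambda(B)^2,\qquad P\cdot Z=0,\qquad(B-P-Z)\cdot D_j\geq0\ \text{ for all }j,
\]
with equality in the last relation when $D_j\subset\supp P$.
\end{prop}

\begin{proof}
If $B$ is positive on $\mathcal C\setminus\{0\}$, then $B\cdot A\geq cH\cdot A\geq c\sqrt{H^2A^2}$ on $\mathcal C$, so $\lambda(B)>0$. If $B\cdot A\leq0$ for some non-zero $A\in\mathcal C$, then testing on $H+sA$ with $s\to\infty$ gives $\lambda(B)\leq0$.

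Suppose $\lambda=\lambda(B)>0$. The sublevel sets of $B$ in $\mathcal C$ are compact, so the infimum is attained at some $A_1$. Put $P=\lambda A_1$. The function $B\cdot A-\lambda\sqrt{A^2}$ is non-negative on $\mathcal C$ and vanishes at $A_1$. Differentiating there shows that $B-P$ is non-negative on $\mathcal C$; also $(B-P)\cdot P=0$. By Farkas' lemma there are an effective $Z$ supported in $D$ and numbers $d_j\geq0$ with $(B-P)\cdot D_j=Z\cdot D_j+d_j$ for all $j$. Pairing with $P$ shows that $Z\cdot P=0$, and that $d_j=0$ when $D_j\subset\supp P$.
\end{proof}

We call a component $D_j$ \emph{null} if $P\cdot D_j=0$. Since $P^2>0$, the Hodge index theorem shows that the null components have negative definite intersection matrix. So any set of null components supports an effective divisor having intersection $-1$ with each of them.

The next fact is standard (compare \cite{DP}). We include the proof because we also need it for the orbifolds of Section \ref{level}.

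\begin{prop}\label{curve}
Let $S$ be a union of components of $D$. Let $\beta$ be a smooth closed real $(1,1)$-form on $\Xb$ with positive integral over each component of $S$. Then $\beta+dd^cf>0$ near $S$ for some smooth function $f$.
\end{prop}

\begin{proof}
Let $\Sigma\subset S$ consist of the crossing points and the orbifold points. Near $\Sigma$ choose $f_0$ with $\beta+dd^cf_0>0$. On each $D_j\subset S$ choose $f_j$ with $\beta+dd^cf_j>0$, smooth except for small logarithmic poles at $\Sigma\cap D_j$. Near $\Sigma$ replace $f_j$ by a regularized maximum of $f_j$ and $f_0-N$, with $N$ large. The resulting functions extend to a smooth function on $\Xb$ that equals $f_0-N$ near $\Sigma$. To gain positivity in the normal directions, add a large multiple of $\sum\chi_je^{-x_j}$. Here $\chi_j\geq0$ is a cut-off supported near $D_j$, vanishing near $\Sigma$ and equal to one on $D_j$ outside a small neighborhood of $\Sigma$.
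\end{proof}

A form that is positive near $D$ may be negative elsewhere. We show that its contribution to $I_k$ is nevertheless asymptotically non-negative.

\begin{prop}\label{beta}
Let $\eta_1$ be a K\"ahler form on $\Xb$, and let $\beta$ be a smooth closed real $(1,1)$-form that is positive near $D$. Let $U_k\subset X$ be open sets that eventually contain any given compact set. Let $\varphi_k\geq0$ be continuous and plurisubharmonic on $U_k$, with $\varphi_k=0$ on $\Omega_0$ and $\int_{U_k}\eta_1\wedge dd^c\varphi_k=1$. Then
\[
\liminf_{k\to\infty}\int_{U_k}\beta\wedge dd^c\varphi_k\geq0 .
\]
\end{prop}

\begin{proof}
Fix $o\in\Omega_0$ and a domain $U\supset\overline\Omega_0$. The $\eta_1$-Laplacian of $\varphi_k$ has bounded mass and vanishes near $o$, and $\varphi_k(o)=0$. By Green's formula, the mean of $\varphi_k$ over $\partial U$ with respect to harmonic measure at $o$ is bounded. As $\varphi_k\geq0$, the sequence is locally uniformly bounded. Pass to a subsequence that realizes the lower limit and converges in $L^1_{\rm loc}$ to a plurisubharmonic function $\varphi\geq0$ on $X$. The current $\Theta=dd^c\varphi$ has finite mass. Since $\beta\geq0$ outside a compact subset of $X$, the lower limit is at least $\int_X\beta\wedge\Theta$.

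By the Skoda--El Mir theorem, the extension $\overline\Theta$ of $\Theta$ by zero is a closed positive current on $\Xb$. Locally $\overline\Theta=dd^cq$ with $q$ plurisubharmonic. The function $q-\varphi$ is pluriharmonic off $D$. It is locally bounded above because $\varphi\geq0$, so it extends plurisubharmonically across $D$. Hence $\varphi\in L^1(\Xb)$, and $\overline\Theta-dd^c\varphi$ is a positive current on $\Xb$ supported in $D$. Therefore
\[
\int_X\beta\wedge\Theta=\int_{\Xb}\beta\wedge(\overline\Theta-dd^c\varphi)\geq0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}: the upper bound]
Assume $\lambda=\lambda(X)>0$, and apply Proposition \ref{zariski} to $B=K+D$. Choose an effective divisor $Z'$ with support $D$ that has negative intersection with every null component. For $1\gg\delta_1\gg\delta_2\gg\delta_3>0$ put
\[
L=(1-\delta_1)P+\delta_3H,\qquad Z+\delta_2Z'=\sum c_jD_j .
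\]
Then $L$ is ample, $L^2\geq(1-\delta_1)^2\lambda^2$, and all $c_j>0$. The divisor
\[
N=K+D-L-\sum c_jD_j=(K+D-P-Z)+\delta_1P-\delta_2Z'-\delta_3H
\]
has positive degree on every $D_j$.

Choose a K\"ahler form $\eta_1\in2\pi c_1(L)$. By Proposition \ref{curve}, choose $\beta\in2\pi c_1(N)$ positive near $D$. The $dd^c$-lemma gives a smooth volume form $\Upsilon$ on $\Xb$ such that $\nu=\Upsilon\prod e^{(1-c_j)x_j}$ satisfies
\[
dd^c\log\nu=\eta_1+\beta\quad\text{on }X .
\]
The form $\nu$ is smooth and positive on $X$, and it has finite mass because $c_j>0$. So Proposition \ref{asym} applies to any exhaustion, with $\nu_k=\nu$. We take $\Omega_0$ large enough to contain the support of a given cut-off function $0\leq\chi\leq1$, $\chi\not\equiv0$.

Fix a small $\delta>0$ and choose regular values $t_k$ with $0\leq t_k+(1-\delta)T_k\leq1$. For any $t_k'\in[t_k,0]$, Proposition \ref{beta} applies to
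\[
\varphi_k=\frac{u_k+T_k}{I_k(\eta_1,t_k')}\quad\text{on }U_k=\{u_k<t_k'\}.
\]
Hence, uniformly for $t\geq t_k$,
\[
I_k(\eta_1+\beta,t)\geq(1-o(1))\,I_k(\eta_1,t)\geq(1-o(1))\,I_k(\eta_1,t_k).
\]
For $t<t_k$ we use $\beta\geq-C\eta_1$, which gives $I_k(\eta_1+\beta,t)\geq-CI_k(\eta_1,t_k)$. The constant $C$ does not depend on $\delta$. Averaging, we find
\[
\overline I_k(\eta_1+\beta)\geq\big(1-\delta-C\delta-o(1)\big)I_k(\eta_1,t_k).
\]
Apply Proposition \ref{hodge} with $\varpi=\chi\eta_1^2$. Letting $\delta\to0$ and then $\chi\to1$, we get
\[
\limsup Y(\partial\Omega_k)\leq-2\pi\sqrt{L^2}\leq-2\pi(1-\delta_1)\lambda .
\]
Since $\delta_1$ and the exhaustion are arbitrary, $\sigma(X)\leq-2\pi\lambda$.
\end{proof}

For the lower bound we must control the components of $D$ outside $\supp P$.

\begin{prop}\label{cusp}
In Proposition \ref{lower} let $n=2$, and let $\alpha$ range over a bounded set of smooth forms. If $A\cdot D_j\geq a>0$, then $\int(\Scal\omega_j)^2\omega_j\leq C$, where $C$ depends only on $(\Xb,D)$, $a$ and the bounded set.
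\end{prop}

\begin{proof}
Fix a metric $\omega^*$ on $D_j^\circ$ of area less than $2\pi a$ which, near each puncture, is a cusp with $\Ric\omega^*=-\omega^*$. Then $\alpha^*=\Ric\omega^*+\omega^*$ is smooth on $D_j$. The Gauss--Bonnet and adjunction formulas give
\[
\int_{D_j}(\alpha-\alpha^*)=2\pi A\cdot D_j-\int\omega^*>0 .
\]
So $\alpha-\alpha^*\geq dd^cq$ on $D_j$, with $q$ smooth and uniformly bounded. The function $f=\log(\omega^*/\omega_j)$ is bounded, and
\[
dd^c(f-q)=\omega^*-\omega_j+\alpha-\alpha^*-dd^cq\geq(e^f-1)\,\omega_j .
\]
The Omori--Yau principle gives $f\leq\sup q-\inf q$. Thus $\omega_j\geq c\,\omega^*$, and $\Scal\omega_j=-1+\alpha/\omega_j$ is uniformly bounded. The area of $\omega_j$ is $\int_{D_j}\alpha+2\pi(K+D)\cdot D_j$, which is bounded as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}: the lower bound]
Let $B=K+D+sH$, where $s\geq0$ and $\lambda(B)>0$. We shall prove that
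\begin{equation}\label{goal}
\sigma(X)\geq-2\pi\lambda(B).
\end{equation}
Taking $s=0$ then completes (a). In case (b), let $s_0$ be the least number for which $K+D+s_0H$ is non-negative on $\mathcal C$. By Proposition \ref{zariski} we have $s_0\geq0$, $\lambda(K+D+s_0H)\leq0$, and $\lambda(B)>0$ for $s>s_0$. As an infimum of linear functions, $\lambda$ is upper semicontinuous. So $\lambda(B)\to0$ as $s\downarrow s_0$, and (b) follows too.

Take $P$ and $Z$ from Proposition \ref{zariski}, and let $S=\supp P$. A component of $Z$ that does not lie in $S$ is null, hence disjoint from $S$, and we discard it. Then
\begin{equation}\label{ineq}
(K+D-Z-P)\cdot D_j\leq0\qquad\text{for all }D_j\subset S .
\end{equation}

\emph{Removing $Z$.} Suppose some null component $\Gamma\subset S$ has $(K+D)\cdot\Gamma<0$. Since $\Gamma^2<0$, it spans an extremal ray. The log minimal model program contracts it by a map $\pi$, and the image pair is projective and divisorially log terminal \cite[Theorem 3.7, Corollary 3.44]{KM}. As $P\cdot\Gamma=0$, the curve $\Gamma$ meets another component of $S$, so the complement of the boundary is still $X$.

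The divisor $P$ is the pull-back of its image, so $P^2$ and $P\cdot Z$ are unchanged. Inequality \eqref{ineq} passes to the image, because $\pi^*\pi_*D_j=D_j+c\Gamma$ with $c\geq0$. We repeat this step as long as possible and keep the same notation. By the classification of surface pairs \cite[Theorem 4.15]{KM}, the final pair is an orbifold of the kind allowed in Section \ref{level}.

On this pair, \eqref{ineq} gives $Z\cdot\Gamma\geq(K+D)\cdot\Gamma\geq0$ for every component $\Gamma$ of $Z$. Hence $Z^2\geq0$, and negative definiteness forces $Z=0$. We have reached
\[
(K+D)\cdot D_j\leq P\cdot D_j\qquad\text{for all }D_j\subset S .
\]

\emph{Choosing $A$ and $\alpha$.} Let $Z'$ be effective, supported on the null components in $S$, and of intersection $-1$ with each of them. For $1\gg\delta\gg\delta'>0$, let $A_0$ be a rational divisor with support $S$ close to $(1+\delta)P-\delta'Z'$. Its coefficients are positive, $A_0^2=P^2+O(\delta)$, and
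\[
A_0\cdot D_j>P\cdot D_j\geq\max\big(0,(K+D)\cdot D_j\big)\qquad\text{for }D_j\subset S .
\]
By Proposition \ref{curve} there is a form $\alpha_0\in2\pi c_1(A_0-K-D)$ that is positive near $S$.

Number the components outside $S$ as $D_1,\dots,D_l$, in such a way that each $D_j$ meets $S\cup D_1\cup\dots\cup D_{j-1}$. Fix smooth forms $\gamma_j\in2\pi c_1(D_j)$, and put
\[
A=A_0+\sum_{j=1}^lm_jD_j,\qquad\alpha=\alpha_0+\sum_{j=1}^lm_j\gamma_j .
\]
We choose the rational numbers $m_1,\dots,m_l\in(0,1)$ one after another. The number
\[
a_j=\frac12\Big(A_0+\sum_{i<j}m_iD_i\Big)\cdot D_j
\]
is positive and depends only on the earlier choices. Let $C_j$ be the constant of Proposition \ref{cusp} for $a=a_j$. Take $m_j$ so small that $m_j|D_j^2|\leq a_j$ and $m_jC_j\leq\delta$. Then $A\cdot D_j\geq a_j$, whatever the later choices are. We also take all $m_j$ so small that $\alpha$ is positive on $S$ and $A^2\leq A_0^2+\delta$.

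Now $A$ is positive on every component of $D$. It is positive on every other curve as well, because $X$ contains no compact curve. So $A$ is ample by the Nakai criterion, and Proposition \ref{lower} applies.

On the components of $S$ we have $\Scal\omega_j\geq-1$. Their total contribution to the expression in parentheses in \eqref{lowerb} is therefore at most $4\pi^2A^2$. Each of the other components contributes at most $2\pi\delta$. Hence
\[
\sigma(X)\geq-\big(4\pi^2P^2+O(\delta)\big)^{1/2}.
\]
Letting $\delta\to0$ proves \eqref{goal}, and with it the theorem.
\end{proof}

\section{Further Remarks}

When $\lambda(X)\leq0$, Theorem \ref{main} does not decide whether $\sigma(X)$ is zero or positive. The upper bound of Jerison and Lee \cite{JL} gives $\sigma(\C^2)=Y(S^3)=4\pi$. LeBrun's theorem suggests that $\sigma(X)>0$ should force the logarithmic Kodaira dimension to be $-\infty$. Our argument does not prove this, because Proposition \ref{asym} asks for volume forms of bounded mass. For the same reason it says nothing about the convex domains considered at the end of \cite{CCY2}.

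In dimension $n\geq3$ we have computed $\sigma(X)$ only under the hypotheses of Theorem \ref{main2}. It is natural to ask whether, when it is negative, $\sigma(X)$ always equals
\[
-2\pi(n-1)\inf\frac{(K+D)\cdot A^{n-1}}{(A^n)^{(n-1)/n}},
\]
the infimum now running over all normal crossing compactifications and all effective ample divisors $A$ with support $D$.

\begin{thebibliography}{CCY2}

\bibitem[BB]{BB} E. Bedford and D. Burns, \emph{Holomorphic mapping of annuli in $\C^n$ and the associated extremal function}, Ann. Scuola Norm. Sup. Pisa \textbf{6} (1979).

\bibitem[BT]{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982).

\bibitem[BeB]{BeB} R. Berman and B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem[CCY1]{CCY1} S. Chanillo, H.-L. Chiu and P. Yang, \emph{Embeddability for 3-dimensional Cauchy--Riemann manifolds and CR Yamabe invariants}, Duke Math. J. \textbf{161} (2012).

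\bibitem[CCY2]{CCY2} S. Chanillo, H.-L. Chiu and P. Yang, \emph{Embedded three-dimensional CR manifolds and the non-negativity of Paneitz operators}, Contemp. Math. \textbf{599} (2013).

\bibitem[CLP]{CLP} X. X. Chen, L. Li and M. P\u aun, \emph{Approximation of weak geodesics and subharmonicity of Mabuchi energy}, Ann. Fac. Sci. Toulouse Math. \textbf{25} (2016).

\bibitem[CY]{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. \textbf{33} (1980).

\bibitem[De]{De} J.-P. Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. \textbf{37} (1993).

\bibitem[DP]{DP} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. \textbf{159} (2004).

\bibitem[Di]{Di} G. Dietrich, \emph{Contact structures, CR Yamabe invariant, and connected sum}, Trans. Amer. Math. Soc. \textbf{374} (2021).

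\bibitem[Go]{Go} J. E. Goodman, \emph{Affine open subsets of algebraic varieties and ample divisors}, Ann. of Math. \textbf{89} (1969).

\bibitem[GL]{GL} B. Guan and Q. Li, \emph{Complex Monge--Amp\`ere equations and totally real submanifolds}, Adv. Math. \textbf{225} (2010); arXiv:0910.1851.

\bibitem[JL]{JL} D. Jerison and J. M. Lee, \emph{The Yamabe problem on CR manifolds}, J. Differential Geom. \textbf{25} (1987).

\bibitem[Ko]{Ko} R. Kobayashi, \emph{K\"ahler--Einstein metric on an open algebraic manifold}, Osaka J. Math. \textbf{21} (1984).

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.

\bibitem[LLS]{LLS} A. Lahdili, E. Legendre and C. Scarpa, \emph{The CR Yamabe invariant and constant scalar curvature Sasaki metrics}, arXiv:2509.00743.

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, 2004.

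\bibitem[Le]{Le} C. LeBrun, \emph{Kodaira dimension and the Yamabe problem}, Comm. Anal. Geom. \textbf{7} (1999).

\bibitem[LL]{LL} S.-Y. Li and H.-S. Luk, \emph{An explicit formula for the Webster pseudo-Ricci curvature on real hypersurfaces and its application for characterizing balls in $\C^n$}, Comm. Anal. Geom. \textbf{14} (2006).

\bibitem[LW]{LW} S.-Y. Li and X. Wang, \emph{Bottom of spectrum of K\"ahler manifolds with a strongly pseudoconvex boundary}, Int. Math. Res. Not. (2012).

\bibitem[RZ]{RZ} F. Rochon and Z. Zhang, \emph{Asymptotics of complete K\"ahler metrics of finite volume on quasiprojective manifolds}, Adv. Math. \textbf{231} (2012).

\bibitem[Sch]{Sch} G. Schumacher, \emph{Asymptotics of K\"ahler--Einstein metrics on quasi-projective manifolds and an extension theorem on holomorphic maps}, Math. Ann. \textbf{311} (1998).

\bibitem[ST]{ST} C. Sung and Y. Takeuchi, \emph{CR Yamabe constant and inequivalent CR structures}, arXiv:2210.16443.

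\bibitem[Ta]{Ta} Y. Takeuchi, \emph{Nonnegativity of the CR Paneitz operator for embeddable CR manifolds}, Duke Math. J. \textbf{169} (2020).

\bibitem[TY]{TY} G. Tian and S.-T. Yau, \emph{Existence of K\"ahler--Einstein metrics on complete K\"ahler manifolds and their applications to algebraic geometry}, in: Mathematical Aspects of String Theory, World Scientific, 1987.

\end{thebibliography}
\end{document}
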